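\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\re}{Re}

\title[Entire solutions below a quadratic]{Entire solutions of the complex
Monge-Amp\`ere equation below a quadratic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An entire plurisubharmonic solution of $\det(u_{i\bar j})=1$ with a positive
quadratic lower bound is known to be a quadratic polynomial. We show that the
Liouville theorem under a quadratic upper bound is false on $\C^n$ for every
$n\geq2$. The first part treats $n\geq3$. When $n\geq4$ we find a non-flat real
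analytic solution with $-|z|^2-C\leq u<|z|^2$, so that no upper bound satisfied
by a quadratic solution can force rigidity. The second part treats $n=2$. It also
provides proper solutions, and counterexamples for the complex Hessian equations,
the $J$-equation and the deformed Hermitian Yang-Mills equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $u$ be a smooth plurisubharmonic function on $\C^n$, $n\geq2$, such that
\begin{align}\label{MA}
\det(u_{i\bar j})=1 .
\end{align}
Then $(u_{i\bar j})$ is a Ricci-flat K\"ahler metric with the Euclidean volume
form. For the real Monge-Amp\`ere equation, the theorem of J\"orgens, Calabi and
Pogorelov says that every entire convex solution is a quadratic polynomial. This
fails for \eqref{MA}: LeBrun \cite{LeBrun} observed that the Taub-NUT metric gives
a non-flat solution on $\C^2$, and other non-quadratic solutions appear in
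\cite{He,PanZhang,Warren}. The Liouville problem asks which growth conditions
single out the quadratic polynomials.

Riebesehl and Schulz \cite{RS} proved that the complex Hessian is constant when it
is bounded. Wang \cite{Wang} proved that $u$ is quadratic when
$u=|z|^2+o(|z|^2)$; he credits the case $u=|z|^2+O(1)$ to unpublished work of
Ko\l odziej. Sz\'ekelyhidi asked (see \cite[Question 1.1]{LiSheng}) whether it is
enough to assume
\begin{align}\label{twosided}
C^{-1}(1+|z|^2)\leq u\leq C(1+|z|^2).
\end{align}
Li and Sheng \cite{LiSheng} answered positively for complete metrics, and Chu and
Liu \cite{ChuLiu} have recently done so in general. Hu and Sheng \cite{HuSheng}
showed that a positive quadratic lower bound alone suffices. Chen, Hu and Sheng
\cite{CHS} proved rigidity for convex solutions with no growth condition.

These results leave open the other one-sided problem: \emph{is a smooth entire
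solution of \eqref{MA} with $|u|\leq C(1+|z|^2)$ a quadratic polynomial?} This is
the form which the Liouville theorem takes for the Poisson equation. It also holds
for the real equation $\sigma_2(D^2u)=1$ in dimensions three and four, by the
Hessian estimates of Warren and Yuan \cite{WY} and of Shankar and Yuan \cite{SY}.
On $\C^2$, equation \eqref{MA} is the complex $\sigma_2$ equation. B\l ocki's
entire solution $2|z_1|(1+|z_2|^2)$, discussed in \cite{Wang}, does not decide the
problem, since it is singular and grows cubically. To our knowledge, neither a
proof nor a smooth counterexample was known.

In this paper we give a negative answer in every dimension. In Section
\ref{sec:high} we construct, for $n\geq4$, a non-flat real analytic solution with
\[
-|z|^2-C\leq u<|z|^2
\]
(cf. Theorem \ref{thm:main}). The upper bound is optimal: every radial upper bound
which admits a solution at all admits a non-flat one (cf. Corollary
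\ref{cor:optimal}). For $n=3$ the same construction gives
$u\leq|z|^2+O(\log|z|)$.

In Section \ref{sec:two} we treat $n=2$, where we obtain $u\leq|z|^2+O(|z|)$
(cf. Theorem \ref{thm:two}). Hence even the one-sided version of Wang's theorem
fails for all $n\geq2$. We also show that positivity and properness do not restore
rigidity (cf. Theorem \ref{thm:proper}). In Section \ref{sec:other} we deduce that
there are non-quadratic entire solutions of
\begin{itemize}
\item the complex $k$-Hessian equation, $2\leq k\leq n$, with
$0\leq u\leq C(1+|z|^2)$ (cf. Corollary \ref{cor:hessian});
\item the $J$-equation and the deformed Hermitian Yang-Mills equation, with both
bounds in \eqref{twosided} (cf. Corollary \ref{cor:dhym}).
\end{itemize}

The local Ricci-flat metrics behind our examples are not new. The separation of
variables in Section \ref{sec:high} is a case of the Hamiltonian $2$-form ansatz of
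Apostolov, Calderbank and Gauduchon \cite{ACG}, with which Apostolov and Cifarelli
\cite{AC} generalized the Taub-NUT metric to $\C^n$. Section \ref{sec:two} uses the
axially symmetric ansatz of Gibbons and Hawking \cite{GH}. Our contribution is to
find global holomorphic coordinates in which the potentials obey the bounds above.
Geometrically, we remove suitable divisors and, where needed, pass to the
universal cover. All the proofs are direct and independent of those papers.

\section{Notations and definitions}
By a \emph{solution} on an open subset of $\C^n$ we mean a real analytic function
$u$ such that $(u_{i\bar j})$ is positive definite and \eqref{MA} holds. It is
\emph{entire} if the open set is $\C^n$. It is \emph{non-flat} if the curvature of
the metric $(u_{i\bar j})$ does not vanish identically. A non-flat solution is not
a quadratic polynomial, even after adding a pluriharmonic function and changing
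holomorphic coordinates. The letter $C$ denotes a constant independent of the
point.

We put $m=n-1$ and write $z=(w,\zeta)\in\C\times\C^m$. We use the variables
\[
\tau=w+\bar w,\qquad t=|\zeta|^2,\qquad s=\log t\quad(\zeta\neq0).
\]
Up to a pluriharmonic term, the flat potential is a function of $\tau$ and $t$:
\begin{align}\label{flat}
|z|^2=\frac{\tau^2}{2}+t-\re(w^2).
\end{align}
For a function $f(\tau,t)$ we write $f_s=tf_t$.

\begin{lem}\label{lem:reduction}
Let $f(\tau,t)$ be real analytic on an open subset of $\{t>0\}$. Suppose that
$f_{\tau\tau}>0$, that $f_s>0$ if $m\geq2$, and that
\begin{align}\label{reduced}
f_s^{\,m-1}\left(f_{\tau\tau}f_{ss}-f_{\tau s}^2\right)=t^m .
\end{align}
Then $U=f(w+\bar w,|\zeta|^2)$ is a solution where it is defined.
\end{lem}
\begin{proof}
By unitary invariance we may compute at $\zeta=(\sqrt t,0,\dots,0)$. There the
complex Hessian of $U$ is
\[
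\begin{pmatrix}
f_{\tau\tau}&f_{\tau s}/\sqrt t\\
f_{\tau s}/\sqrt t&f_{ss}/t
\end{pmatrix}
\oplus\frac{f_s}{t}\,I_{m-1}.
\]
By the assumptions it is positive definite with determinant one.
\end{proof}

\begin{rmk}\label{rmk:dense}
A real analytic function on $\C^n$ which is a solution on a dense open set is an
entire solution. Indeed, by continuity its complex Hessian is everywhere
semi-positive with determinant one.
\end{rmk}

We shall detect curvature on a single complex line.

\begin{lem}\label{lem:nonflat}
Let $u$ be an entire solution and let $\lambda(z_1)=u_{1\bar1}(z_1,0)$. Then $u$ is
non-flat in each of the following cases:
\begin{enumerate}
\item $\lambda$ is bounded and not constant;
\item $u(z_1,0)\leq C\log(2+|z_1|)$.
\end{enumerate}
\end{lem}
\begin{proof}
We have
$R_{1\bar11\bar1}=-u_{1\bar11\bar1}+u^{i\bar j}u_{11\bar j}u_{i\bar1\bar1}$, and the
last term is non-negative. If the metric is flat, $\lambda$ is therefore
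subharmonic on $\C$. A bounded subharmonic function on $\C$ is constant, which
excludes (1). Moreover the mean of $\lambda$ on each disc centered at $0$ is at
least $\lambda(0)>0$. So the mean of $u(\cdot,0)$ on $\{|z_1|=R\}$ is at least
$u(0)+\lambda(0)R^2$, which excludes (2).
\end{proof}

\section{The solutions in dimension at least three}\label{sec:high}
Throughout this section $m=n-1\geq2$. Our goal is the following theorem.

\begin{thm}\label{thm:main}
For every $n\geq4$ there is a non-flat entire solution on $\C^n$ with
\[
-|z|^2-C\leq u(z)<|z|^2 .
\]
On $\C^3$ there is a non-flat entire solution with
\[
-|z|^2\leq u(z)\leq|z|^2+C\log(2+|z|).
\]
\end{thm}

\subsection{The potential}
We first introduce the functions of one variable which enter the construction.

\begin{defn}
For $b>1$ we set
\[
K(b)=(b^m-1)^{1/m},\qquad E(b)=\int_b^\infty\frac{d\sigma}{\sigma^m-1},
\qquad T(b)=b-E(b).
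\]
\end{defn}

These functions are real analytic, and
\begin{align}\label{derivatives}
T'=\Big(\frac bK\Big)^{m},\qquad K'=\Big(\frac bK\Big)^{m-1},
\qquad\frac{K'}{K}=\frac{T'}{b}.
\end{align}
The integral $E$ diverges as $b\to1$ and tends to zero as $b\to\infty$. Hence $T$ is
an increasing bijection from $(1,\infty)$ to $\R$.

\begin{lem}\label{lem:coordinates}
For every $\tau\in\R$ and $t\geq0$ there is exactly one pair $a\geq0$, $b>1$ with
\begin{align}\label{ab}
\tau=1+a-T(b),\qquad t=aK(b).
\end{align}
The resulting functions $a$ and $b$ of $(w,\zeta)$ are real analytic on $\C^n$.
\end{lem}
\begin{proof}
Eliminating $a$, we have to solve $\tau=1+t/K(b)-T(b)$. For $t\geq0$ the right hand
side has derivative $-tK'/K^2-T'<0$ in $b$. It tends to $+\infty$ as $b\to1$ and to
$-\infty$ as $b\to\infty$. This gives existence and uniqueness. The analytic
implicit function theorem applies at every point, including those with $t=0$. So
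$b$ and $a=t/K(b)$ are real analytic on $\C^n$.
\end{proof}

\begin{defn}\label{defn:potential}
With $a$ and $b$ given by \eqref{ab}, we set
\[
f(\tau,t)=\frac{a^2}{2}+a+\int_1^b(\sigma-1)T'(\sigma)\,d\sigma,
\qquad U(w,\zeta)=f(w+\bar w,|\zeta|^2).
\]
\end{defn}

The integrand is positive, and it is bounded near $\sigma=1$. Thus $U$ is a
positive real analytic function on $\C^n$.

\subsection{The Monge-Amp\`ere equation}

\begin{lem}\label{lem:solves}
The function $U$ is a non-flat entire solution.
\end{lem}
\begin{proof}
We work first on $\{t>0\}=\{a>0\}$. By \eqref{derivatives} and \eqref{ab},
\begin{align}\label{differentials}
d\tau=da-T'\,db,\qquad ds=\frac{da}{a}+\frac{T'}{b}\,db .
\end{align}
It follows that
\[
(1+a-b)\,d\tau+ab\,ds=(a+1)\,da+(b-1)T'\,db=df,
\]
that is, $f_\tau=1+a-b$ and $f_s=ab>0$. The two relevant Jacobians are
\[
\frac{\partial(f_\tau,f_s)}{\partial(a,b)}=a+b,\qquad
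\frac{\partial(\tau,s)}{\partial(a,b)}=\frac{(a+b)T'}{ab}.
\]
Their quotient is $f_{\tau\tau}f_{ss}-f_{\tau s}^2=ab/T'$. Therefore
\[
f_s^{\,m-1}\left(f_{\tau\tau}f_{ss}-f_{\tau s}^2\right)
=\frac{(ab)^m}{T'}=a^mK^m=t^m .
\]
When $s$ is fixed, \eqref{differentials} gives $da=-(aT'/b)\,db$, and so
\begin{align}\label{ftautau}
f_{\tau\tau}=\frac{b+aT'}{(a+b)T'}>0 .
\end{align}
By Lemma \ref{lem:reduction} and Remark \ref{rmk:dense}, $U$ is an entire solution.

Formula \eqref{ftautau} extends by continuity to the line $\zeta=0$. There $a=0$,
the function $b$ takes every value in $(1,\infty)$, and
$U_{w\bar w}=1/T'=1-b^{-m}$. This is bounded and not constant, so $U$ is non-flat by
Lemma \ref{lem:nonflat}.
\end{proof}

\subsection{The comparison with the flat potential}
The difference between $f$ and the flat potential turns out to be affine in $a$,
with negative slope.

\begin{lem}\label{lem:difference}
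Let
\[
H(b)=\int_1^b(\sigma-1)T'(\sigma)\,d\sigma-\frac{(T(b)-1)^2}{2}.
\]
Then
\begin{align}\label{difference}
f-\frac{\tau^2}{2}-t=a\,\big(T(b)-K(b)\big)+H(b)\leq H(b).
\end{align}
Moreover $H$ is strictly increasing, and $H'(b)=O(b^{1-m})$ as $b\to\infty$.
\end{lem}
\begin{proof}
By \eqref{ab},
\[
\frac{\tau^2}{2}+t=\frac{a^2}{2}+a(1-T)+\frac{(T-1)^2}{2}+aK .
\]
Subtracting this from $f$ gives the identity in \eqref{difference}.

Since $b>K$, formula \eqref{derivatives} shows that $T-K$ is strictly increasing.
Since $m\geq2$, both $T(b)-b$ and $K(b)-b$ tend to zero as $b\to\infty$. Hence $T<K$
on $(1,\infty)$, and the inequality in \eqref{difference} follows from $a\geq0$.

Finally $H'=(b-T)T'=ET'>0$. As $b\to\infty$ we have $T'\to1$ and
$E=O(b^{1-m})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u_0=U-\re(w^2)$. It has the same complex Hessian as $U$, so it is a non-flat
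entire solution. From $U>0$, \eqref{flat} and \eqref{difference} we get
\[
-|z|^2\leq u_0\leq|z|^2+H(b).
\]

If $n\geq4$, then $m\geq3$ and $H'$ is integrable at infinity. So $H$ increases
strictly to a finite limit $H_\infty$, and $u=u_0-H_\infty$ has the required
properties.

If $n=3$, then $H(b)\leq C+C\log b$ for all $b>1$. When $b\geq2$ we have $K\geq1$,
hence $a\leq t$, and
\[
b=1+a-\tau+E(b)\leq1+t+|\tau|+E(2)\leq C(1+|z|^2).
\]
Thus $H(b)\leq C\log(2+|z|)$ everywhere, and we take $u=u_0$.
\end{proof}

\begin{cor}\label{cor:optimal}
Let $n\geq4$.
\begin{enumerate}
\item Every quadratic solution lies strictly above a non-flat entire solution of
at most quadratic growth.
\item Let $g:[0,\infty)\to\R$ be any function. If some smooth plurisubharmonic
function on $\C^n$ satisfies \eqref{MA} and is bounded above by $g(|z|)$, then so
does a non-flat entire solution.
\end{enumerate}
\end{cor}
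\begin{proof}
Let $u$ be given by Theorem \ref{thm:main}. A quadratic solution has the form
$|Az|^2+P$, where $A$ is complex linear with $|\det A|=1$ and $P$ is a pluriharmonic
polynomial of degree at most two. The function $u(Az)+P$ proves (1).

Let $\tilde u\leq g(|z|)$ be as in (2). By the arithmetic-geometric mean inequality
$\sum_j\tilde u_{j\bar j}\geq n$, so $\tilde u-|z|^2$ is subharmonic. The maximum
principle gives $g(R)\geq R^2+\tilde u(0)$ for all $R\geq0$. Hence
$u+\tilde u(0)<g(|z|)$.
\end{proof}

\begin{rmk}
Along the line $\zeta=0$ we have $b\to1$ and $U\to0$ as $\re w\to+\infty$. There
$u-|z|^2=-2(\re w)^2+O(1)$, which is why Theorem \ref{thm:main} is consistent with
\cite{Wang}. The positive real axis of this line has finite length, because
$\sqrt{T'}$ is integrable near $b=1$. So the metric is incomplete. We make no claim
about the Liouville problem under an additional completeness assumption.
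\end{rmk}

\section{The solutions in dimension two}\label{sec:two}
For $m=1$ the integral $E$ diverges. On the other hand, \eqref{reduced} now becomes
linear after a partial Legendre transform. We use this to prove two results.

\begin{thm}\label{thm:two}
There is a non-flat entire solution on $\C^2$ with
\[
-|z|^2-1\leq u(z)\leq|z|^2+C(1+|z|).
\]
\end{thm}

\begin{thm}\label{thm:proper}
For every $n\geq2$ and $\delta>0$ there is a non-flat entire solution on $\C^n$ with
\[
\log(1+|z|^2)\leq u(z)\leq(1+\delta)|z|^2+C .
\]
\end{thm}

\subsection{The Gibbons-Hawking ansatz}

\begin{lem}\label{lem:legendre}
Let $v(p,t)$ be real analytic on $\R\times(0,\infty)$, with $v_{pp}>0$ and
\begin{align}\label{linear}
v_{ss}+t\,v_{pp}=0 .
\end{align}
Put $\tau=v_p$, and regard $f=pv_p-v$ as a function of $(\tau,t)$. Then
$f_{\tau\tau}=1/v_{pp}>0$, and \eqref{reduced} holds with $m=1$.
\end{lem}
\begin{proof}
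As $v_{pp}>0$, the map $(p,t)\mapsto(\tau,t)$ is an analytic diffeomorphism onto its
image. We have $df=p\,d\tau-v_s\,ds$. Hence $f_\tau=p$, $f_s=-v_s$ and
$f_{\tau\tau}=1/v_{pp}$. Dividing the Jacobians of $(p,-v_s)$ and of $(v_p,s)$ with
respect to $(p,s)$, we find $f_{\tau\tau}f_{ss}-f_{\tau s}^2=-v_{ss}/v_{pp}=t$.
\end{proof}

The functions $p^2/2-t$ and $\log(4t)$ solve \eqref{linear}. Further solutions come
from point charges on the $p$-axis. For $c\in\R$ let
\[
r_c=\sqrt{(p-c)^2+4t},\qquad\theta_c=\arsinh\frac{p-c}{2\sqrt t},
\qquad v^c=(p-c)\theta_c-r_c .
\]
Differentiation gives
\[
v^c_p=\theta_c,\qquad v^c_{pp}=\frac1{r_c},\qquad v^c_s=-\frac{r_c}{2},
\qquad v^c_{ss}=-\frac{t}{r_c}.
\]
So $v^c$ solves \eqref{linear}, and $pv^c_p-v^c=r_c+c\,\theta_c$.

\begin{defn}
Let $D=\{(p,t):t>0\}\cup\{(p,0):|p|<1\}$. On $D$ the functions
$N_+=r_1+1-p$ and $N_-=r_{-1}+1+p$ are positive, and we set
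\[
\ell=\log\frac{N_-}{N_+},\qquad h=r_1+r_{-1}-\log(N_+N_-).
\]
For $t>0$ we also set $\hat v=v^1+v^{-1}+\log(4t)$.
\end{defn}

\begin{lem}\label{lem:pair}
The functions $\ell$ and $h$ are real analytic on a neighborhood of $D$ in $\R^2$,
and they have the following properties.
\begin{enumerate}
\item For $t>0$, the function $\hat v$ solves \eqref{linear}, $\hat v_p=\ell$ and
$p\hat v_p-\hat v=h$.
\item The function $\ell$ is odd in $p$ and $\ell_p=1/r_1+1/r_{-1}$. For each
$t\geq0$ it maps the interval $\{p:(p,t)\in D\}$ onto $\R$.
\item The function $h$ is even in $p$, and $|\ell|-1\leq h\leq|\ell|+2r_0+2$.
\end{enumerate}
\end{lem}
\begin{proof}
Analyticity holds because $r_{\pm1}$ and $N_\pm$ are positive on $D$. For $t>0$ we
have
\[
\theta_1=-\log\frac{N_+}{2\sqrt t},\qquad\theta_{-1}=\log\frac{N_-}{2\sqrt t}.
\]
Hence $\theta_1+\theta_{-1}=\ell$ and
$\theta_1-\theta_{-1}=\log(4t)-\log(N_+N_-)$. This proves (1), and also (2) for
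$t>0$. For $t=0$, (2) follows from $\ell=\log\frac{1+p}{1-p}$.

The reflection $p\mapsto-p$ exchanges $r_1$ with $r_{-1}$ and $N_+$ with $N_-$. So
$h$ is even, and in (3) we may assume $p\geq0$. Then $\ell\geq0$,
$2\leq N_-\leq2r_{-1}$, and
\[
h=\ell+r_1+r_{-1}-2\log N_- .
\]
The upper bound follows from $r_{\pm1}\leq r_0+1$. The lower bound follows from
$r-2\log(2r)\geq2-2\log4>-1$, valid for all $r>0$.
\end{proof}

\subsection{The solution with linear excess}

\begin{proof}[Proof of Theorem \ref{thm:two}]
By Lemma \ref{lem:pair}(2), for $\tau\in\R$ and $t\geq0$ the equation
\[
\tau=p+\ell(p,t)
\]
has exactly one root $p$ with $(p,t)\in D$. By the implicit function theorem, $p$ is
a real analytic function of $(w,\zeta)\in\C^2$. We set
\[
U=\frac{p^2}{2}+t+h(p,t).
\]
For $t>0$ this is the function which Lemma \ref{lem:legendre} associates with
$v=p^2/2-t+\hat v$. By Lemma \ref{lem:reduction} and Remark \ref{rmk:dense}, $U$ is
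an entire solution. On the line $\zeta=0$ the function $p$ ranges over $(-1,1)$,
and by continuity
\[
U_{w\bar w}=\frac1{1+\ell_p}=\frac{1-p^2}{3-p^2}.
\]
Hence $U$ is non-flat by Lemma \ref{lem:nonflat}(1).

Since $p$ and $\ell$ have the same sign, $|\tau|=|p|+|\ell|$. Using Lemma
\ref{lem:pair}(3) and $r_0\leq|p|+2|\zeta|$, we obtain
\[
-1\leq U\leq\frac{\tau^2}{2}+t+2|\tau|+4|\zeta|+2 .
\]
By \eqref{flat}, the function $u=U-\re(w^2)$ satisfies the stated bounds.
\end{proof}

\begin{rmk}
We do not know whether the excess terms $C(1+|z|)$ for $n=2$ and $C\log(2+|z|)$ for
$n=3$ can be removed. Thus Corollary \ref{cor:optimal} remains open in these two
dimensions.
\end{rmk}

\subsection{The proper solutions}
We now replace the term $p^2/2-t$ by a unit charge at the origin.

\begin{proof}[Proof of Theorem \ref{thm:proper}]
It is enough to treat $n=2$, since adding $|z_3|^2+\dots+|z_n|^2$ preserves all the
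assertions. Let $\epsilon=\delta/3$. In this proof $t=|z_1z_2|^2$.

\emph{Definition of the function.} For fixed $z\in\C^2$ consider
\[
\Phi(p)=p-|z_1|^2e^{-\epsilon\ell(p,t)}+|z_2|^2e^{\epsilon\ell(p,t)}
\]
on the interval $\{p:(p,t)\in D\}$. By Lemma \ref{lem:pair}(2) we have
$\Phi'\geq1$, and $\Phi$ is negative near the left end and positive near the right
end. So $\Phi$ has a unique zero $p=p(z)$, which is real analytic on $\C^2$. At this
zero we put
\[
X=|z_1|^2e^{-\epsilon\ell},\qquad Y=|z_2|^2e^{\epsilon\ell},
\qquad u=X+Y+\epsilon(h+1).
\]
These functions are real analytic on $\C^2$. From $X-Y=p$ and $XY=t$ we get
$X+Y=r_0$.

\emph{The equation.} Near a point with $z_1z_2\neq0$ we use the holomorphic
coordinates $w=\frac12\log(z_1/z_2)$ and $\zeta=z_1z_2$. They satisfy
$dw\wedge d\zeta=dz_1\wedge dz_2$, so \eqref{MA} is unchanged, and $t=|\zeta|^2$.
Since $\theta_0=\frac12\log(X/Y)$, we have
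\[
\tau=\log|z_1/z_2|=\theta_0+\epsilon\ell .
\]
Thus $u-\epsilon=r_0+\epsilon h$ is the function which Lemma \ref{lem:legendre}
associates with $v=v^0+\epsilon\hat v$. By Lemma \ref{lem:reduction} and Remark
\ref{rmk:dense}, $u$ is an entire solution.

\emph{The bounds.} Exchanging $z_1$ and $z_2$ changes the sign of $p$ and preserves
$u$. So we may assume $p\geq0$, and then $\ell\geq0$. We have
$|z|^2\leq r_0e^{\epsilon\ell}$, and Lemma \ref{lem:pair}(3) gives
\[
u\geq r_0+\epsilon\ell\geq\log\big((1+r_0)e^{\epsilon\ell}\big)\geq\log(1+|z|^2).
\]
If $p\geq1/2$, then $X\geq1/2$, so $\epsilon\ell\leq\log(2|z|^2)$. If $p\leq1/2$,
then $\ell\leq\ell(1/2,0)=\log3$, because $\ell_p$ decreases in $t$. In both cases
Lemma \ref{lem:pair}(3) yields
\begin{align}\label{upper}
u\leq(1+2\epsilon)r_0+\log(1+2|z|^2)+C .
\end{align}
Moreover $0\leq p\leq|z_1|^2-|z_2|^2$, so $r_0^2=p^2+4t\leq|z|^4$. Hence
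$u\leq(1+3\epsilon)|z|^2+C$.

Finally, on the line $z_2=0$ we have $r_0=|p|<1$. By \eqref{upper} and Lemma
\ref{lem:nonflat}(2), $u$ is non-flat.
\end{proof}

\section{The examples for related equations}\label{sec:other}
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $(u_{i\bar j})$, and let
$\sigma_k(\lambda)$ be their $k$-th elementary symmetric polynomial.

\subsection{The complex Hessian equations}

\begin{cor}\label{cor:hessian}
Let $2\leq k\leq n$. There is a non-quadratic real analytic plurisubharmonic
function $u$ on $\C^n$ with $0\leq u\leq C(1+|z|^2)$, such that $\sigma_k(\lambda)=1$
and $\sigma_j(\lambda)>0$ for $1\leq j<k$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:proper} on $\C^k$, and regard the solution as a function on
$\C^n$. It has $k$ positive eigenvalues with product one, and the others vanish.
\end{proof}

\subsection{The $J$-equation and the deformed Hermitian Yang-Mills equation}
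For these two equations, even the two-sided condition \eqref{twosided} does not
imply rigidity.

\begin{cor}\label{cor:dhym}
Let $n\geq2$ and $\pi/2<\Theta<n\pi/2$. Each of the equations
\[
\sum_{j=1}^n\frac1{\lambda_j}=1,\qquad\qquad\sum_{j=1}^n\arctan\lambda_j=\Theta
\]
is satisfied by a non-quadratic real analytic function on $\C^n$ for which
\eqref{twosided} holds and $(u_{i\bar j})\geq C^{-1}I$.
\end{cor}
\begin{proof}
Write $z=(z',z'')\in\C^2\times\C^{n-2}$. Let $\psi(z')\geq0$ be given by Theorem
\ref{thm:proper}, and let $\nu$ and $1/\nu$ be its eigenvalues at a point. Since
$(1+\nu)^{-1}+(1+1/\nu)^{-1}=1$, the first equation is satisfied by
\[
u=1+\frac n2\big(\psi(z')+|z'|^2\big)+n|z''|^2 .
\]

For the second, choose $\alpha\in(\pi/2,\pi)$ and $\beta\in(0,\pi/2)$ with
$\alpha+(n-2)\beta=\Theta$, and set
\[
u=1+\frac{\psi(z')-\cos\alpha\,|z'|^2}{\sin\alpha}+\tan\beta\,|z''|^2 .
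\]
The first two eigenvalues are $\lambda_1=(\nu-\cos\alpha)/\sin\alpha$ and
$\lambda_2=(\nu^{-1}-\cos\alpha)/\sin\alpha$. They are positive, and
\[
(1+i\lambda_1)(1+i\lambda_2)
=\frac{\nu+\nu^{-1}-2\cos\alpha}{\sin^2\alpha}\,e^{i\alpha}.
\]
Hence $\arctan\lambda_1+\arctan\lambda_2=\alpha$, and the total phase is $\Theta$.

In both cases $u-1$ is a positive multiple of $\psi$ plus a positive definite
Hermitian form. This gives the remaining assertions.
\end{proof}

\begin{rmk}
The real counterpart of the second equation is the special Lagrangian equation. By
a theorem of Yuan \cite{Yuan}, all of its smooth entire solutions with
$\Theta>(n-2)\pi/2$ are quadratic. Corollary \ref{cor:dhym} shows that the complex
analogue fails even under \eqref{twosided}, and even for phases arbitrarily close
to $n\pi/2$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{ACG} V.\ Apostolov, D.M.J.\ Calderbank and P.\ Gauduchon,
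\textsl{Hamiltonian 2-forms in K\"ahler geometry. I. General theory},
J. Differential Geom. {\bf 73} (2006), 359--412.

\bibitem{AC} V.\ Apostolov and C.\ Cifarelli, \textsl{Hamiltonian 2-forms and new
explicit Calabi-Yau metrics and gradient steady K\"ahler-Ricci solitons on $\C^n$},
arXiv:2305.15626.

\bibitem{CHS} H.\ Chen, J.\ Hu and L.\ Sheng, \textsl{Pogorelov interior estimates
and a Liouville theorem for the complex Monge-Amp\`ere equation}, arXiv:2609.18265.

\bibitem{ChuLiu} J.\ Chu and Y.\ Liu, \textsl{Quadratic growth rigidity for the
complex Monge-Amp\`ere equation}, arXiv:2610.26016.

\bibitem{GH} G.W.\ Gibbons and S.W.\ Hawking, \textsl{Gravitational
multi-instantons}, Phys. Lett. B {\bf 78} (1978), 430--432.

\bibitem{He} W.\ He, \textsl{Entire solutions of Donaldson's equation},
arXiv:1002.4851.

\bibitem{HuSheng} J.\ Hu and L.\ Sheng, \textsl{Interior $C^2$ estimates and a
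Liouville theorem for the complex Monge-Amp\`ere equation under a quadratic lower
bound}, arXiv:2610.28375.

\bibitem{LeBrun} C.\ LeBrun, \textsl{Complete Ricci-flat K\"ahler metrics on $\C^n$
need not be flat}, Proc. Sympos. Pure Math. {\bf 52}, Part 2 (1991), 297--304.

\bibitem{LiSheng} A.-M.\ Li and L.\ Sheng, \textsl{A Liouville theorem on the PDE
$\det(f_{i\bar j})=1$}, arXiv:1809.00824.

\bibitem{PanZhang} Y.\ Pan and Y.\ Zhang, \textsl{Non-quadratic solutions to the
Monge-Amp\`ere equation}, arXiv:2504.17625.

\bibitem{RS} D.\ Riebesehl and F.\ Schulz, \textsl{A priori estimates and a
Liouville theorem for complex Monge-Amp\`ere equations}, Math. Z. {\bf 186} (1984),
57--66.

\bibitem{SY} R.\ Shankar and Y.\ Yuan, \textsl{Hessian estimates for the sigma-2
equation in dimension four}, Ann. of Math. (2) {\bf 201} (2025), 489--513.

\bibitem{Wang} Y.\ Wang, \textsl{A Liouville theorem for the complex
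Monge-Amp\`ere equation}, arXiv:1303.2403.

\bibitem{Warren} M.\ Warren, \textsl{Nonpolynomial entire solutions to $\sigma_k$
equations}, Comm. Partial Differential Equations {\bf 41} (2016), 848--853.

\bibitem{WY} M.\ Warren and Y.\ Yuan, \textsl{Hessian estimates for the sigma-2
equation in dimension 3}, Comm. Pure Appl. Math. {\bf 62} (2009), 305--321.

\bibitem{Yuan} Y.\ Yuan, \textsl{Global solutions to special Lagrangian equations},
Proc. Amer. Math. Soc. {\bf 134} (2006), 1355--1358.

\end{thebibliography}
\end{document}
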